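\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title{On the classification of Levi-flat hypersurfaces in complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Que}{Question}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\CP{\mathbb{CP}}
\def\Cont{\mathcal{C}}
\def\F{\mathcal{F}}
\def\dbar{\overline{\partial}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
We prove that a compact connected $\Cont^\infty$ Levi-flat hypersurface in a complex torus of any dimension either is foliated by parallel hyperplanes or is a Levi scroll. This settles a classification problem of Ohsawa. The proof rests on a Bochner--Hartogs type theorem for CR maps, which also shows that a compact $\Cont^\infty$ Levi-flat hypersurface in a K\"ahler manifold is real analytic unless it carries a transverse invariant measure.
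\end{abstract}

\maketitle

\section{Introduction}

A real hypersurface of a complex manifold is Levi-flat if it is foliated by complex hypersurfaces. Such hypersurfaces abound locally, but compact ones are scarce, and one hopes to list them all when the ambient manifold is simple. In this paper we do so for complex tori.

A torus may contain Levi-flat hypersurfaces whose leaves are parallel hyperplanes. It may also contain curved ones, built on the pattern of the examples of Ohsawa \cite{O82} and Nemirovski \cite{N} and known as \emph{Levi scrolls} (Definition \ref{scroll}). Ohsawa \cite{O06} took up the problem of whether there are any others, and obtained partial results for real analytic hypersurfaces in tori of dimension two. For higher dimensions he proved the following.

\begin{Thm*}[Ohsawa \cite{O07}]
A compact K\"ahler manifold of dimension $\geq 3$ contains no compact real analytic Levi-flat hypersurface with Stein complement.
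\end{Thm*}

This theorem, and the results of Ohsawa \cite{O09} and Brunella \cite{Bru} on holomorphic foliations of tori, leave two difficulties. They do not reach abelian surfaces. They also need a holomorphic foliation around the hypersurface, and this may fail to exist, even locally, when the hypersurface is only $\Cont^\infty$. We remove both restrictions.

\begin{MainTheorem}
Let $X$ be a complex torus of dimension $n\geq2$, and $M\subset X$ a compact connected $\Cont^\infty$ Levi-flat hypersurface. Then $M$ is one of the following:
\begin{enumerate}
\item a translate of a real subtorus of real codimension one;
\item the preimage of a smooth simple closed curve under a homomorphism of $X$ onto an elliptic curve;
\item a Levi scroll.
\end{enumerate}
\end{MainTheorem}

Our starting point is an idea of Adachi \cite{A}. He observed that uniform pseudoconvexity of the two sides of $M$, in the sense of Takeuchi, makes $\Cont^\infty$ CR sections of a holomorphic line bundle rigid: they all come from the ambient space. We apply this principle to the Levi foliation itself, viewed as the CR map $p\mapsto T^{1,0}_pM$. This requires a nonlinear extension theorem (Theorem \ref{extension}), which has two consequences beyond tori.
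\begin{itemize}
\item A compact $\Cont^\infty$ Levi-flat hypersurface without transverse invariant measure in a K\"ahler manifold is real analytic (Corollary \ref{chaotic}).
\item Ohsawa's theorem above holds for $\Cont^\infty$ hypersurfaces (Corollary \ref{stein}).
\end{itemize}
Once the foliation has been extended, abelian surfaces are handled by a variant of Bogomolov's inequality.

The closest earlier results in the $\Cont^\infty$ category are those of Brinkschulte \cite{Bri} and Biard--Iordan \cite{BI}. They exclude, in dimension $\geq3$, Levi-flat hypersurfaces whose normal bundle is positive in all leaf directions. Real analytic Levi-flat hypersurfaces without invariant measure in surfaces were studied by Canales Gonz\'alez \cite{C}.

Section 2 fixes the terminology. Section 3 describes the examples and classifies the hypersurfaces that have a linear leaf. The extension theorem is proved in \S4 and the inequality in \S5. In \S6 we show that a linear leaf always exists, and close with two questions.

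\section{Levi-flat hypersurfaces}

Throughout, $M$ is a non-empty compact $\Cont^\infty$ Levi-flat hypersurface without boundary in a complex manifold $X$ of dimension $n\geq2$, and $\F$ is its Levi foliation. A subset of $M$ is \emph{saturated} if it is a union of leaves. We normalize $d^c$ by $dd^c=i\partial\dbar$.

\subsection{The normal bundle}
The normal bundle is $N=T^{1,0}X|_M/T^{1,0}M\simeq\C\otimes(TM/T\F)$. The transverse coordinate $t$ of a foliated chart gives a frame $\partial_t$ of $N$ that is holomorphic along the leaves. Two such frames differ by a leafwise constant real factor. A hermitian metric $h$ on $N$ has leafwise curvature $\Theta_h=-dd^c\log|\partial_t|_h^2$.

\begin{Def}
$N$ is \emph{partially positive} if it has a $\Cont^\infty$ metric whose leafwise curvature has at least one positive eigenvalue at every point.
\end{Def}

If $h$ is induced by a defining function $r$, then $\Theta_h/2$ is the boundary value of the tangential Levi form of $-\log|r|$. So partial positivity is a boundary form of the Takeuchi condition of \cite{A} with $q=n-1$.

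Suppose that $X$ is K\"ahler, and let $\Delta_\F=\tr dd^c$ be the leafwise Laplacian. A probability measure $m$ on $M$ is \emph{harmonic} if $\int\Delta_\F u\,dm=0$ for all $u\in\Cont^\infty(M)$. Its support is saturated \cite{G}. The next lemma is standard (cf.\ \cite{DK,C}).

\begin{Lem}\label{HB}
If $\int\tr\Theta_h\,dm>0$ for every harmonic measure $m$, then $N$ has a metric $h'$ with $\tr\Theta_{h'}>0$. In particular $N$ is partially positive.
\end{Lem}

\begin{proof}
Otherwise the affine space $\tr\Theta_h+\Delta_\F\Cont^\infty(M)$ misses the open cone of positive continuous functions. The Hahn--Banach theorem then gives a harmonic measure with $\int\tr\Theta_h\,dm\leq0$.
\end{proof}

\subsection{CR maps}\label{CRmaps}
A $\Cont^\infty$ map from $M$ to a complex manifold is \emph{CR} if it is holomorphic on each leaf. Locally, a $\Cont^\infty$ CR function $f$ has a $\Cont^\infty$ extension $\tilde f$ such that $\dbar\tilde f$ vanishes to infinite order on $M$ (use \cite[Lemma 4.2]{A} and Borel's lemma). In holomorphic coordinates $x$, the functions $\partial^\alpha f:=\partial_x^\alpha\tilde f|_M$ are CR and independent of $\tilde f$. They satisfy
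\begin{equation}\label{contact}
d(\partial^\alpha f)=\sum_j(\partial_j\partial^\alpha f)\,dx_j\quad\text{on }TM.
\end{equation}
Thus a CR map has a formal holomorphic Taylor series at each point of $M$. These series transform in the usual way under holomorphic changes of coordinates in the source and the target.

\subsection{Invariant curves}
The following remark will be applied to holonomy maps.

\begin{Lem}\label{segment}
Let $\Gamma$ be a germ of regular $\Cont^1$ curve through $0\in\C$ that is invariant under $\zeta\mapsto\mu\zeta$, where $0<|\mu|<1$. Then $\Gamma$ is a germ of a real line.
\end{Lem}

\begin{proof}
The tangent line at $0$ is invariant, so $\mu$ is real. For $\zeta\in\Gamma\setminus\{0\}$, the points $\mu^k\zeta\in\Gamma$ tend to $0$ along $\R\zeta$. Hence $\R\zeta$ is the tangent line.
\end{proof}

\section{Levi-flat hypersurfaces in tori}

In this section $X$ is a complex torus with a flat metric, and $M$ is connected. The \emph{Gauss map} $\gamma\colon M\to\CP^{n-1}$ sends $p$ to the hyperplane $T_p^{1,0}M\subset\C^n$. It is a CR map. The flat metric induces a metric on $N$ whose leafwise curvature is the pull-back of the Fubini--Study form by $\gamma$. A leaf is \emph{linear} if $\gamma$ is constant on it. Since leaves are complete, a linear leaf is the image of an affine hyperplane.

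\subsection{Levi scrolls}

\begin{Def}\label{scroll}
Let $\pi\colon X\to E$ be a homomorphism onto an elliptic curve, with connected kernel $T$. Let $\ell$ be a holomorphic $1$-form on $X$ with $\ell|_T\neq0$. Let $\alpha$ be a meromorphic $1$-form on $E$ whose poles are simple and form a non-empty set $A$. We call $M$ a \emph{Levi scroll} if, for some such data, $M$ contains $\pi^{-1}(A)$ and $M\setminus\pi^{-1}(A)$ is an integral hypersurface of the closed form $\im(\ell+\pi^*\alpha)$.
\end{Def}

A scroll meets each fiber over $E\setminus A$ in finitely many translates of a fixed real subtorus of codimension one in $T$. Their position is a multivalued harmonic function on $E\setminus A$.

\begin{Ex}
Let $X=E\times\C/(\Z+i\Z)$, and let $f$ be a non-constant elliptic function on $E$ with simple zeros and poles. The closure of $\{\im(f(z)e^{2\pi iw})=0\}$ is a Levi scroll, with $\ell=2\pi i\,dw$ and $\alpha=df/f$.
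\end{Ex}

\subsection{Pseudoconvexity}
Each component $D$ of $X\setminus M$ is locally pseudoconvex and has boundary $M$. By Oka's lemma on the universal cover, $-\log\dist(\cdot,M)$ is plurisubharmonic on $D$. We need a special case of a theorem of Hirschowitz, and a well-known complement to it.

\begin{Thm}[\cite{H75}]\label{hirschowitz}
A locally pseudoconvex domain in a complex torus either is Stein or contains a non-constant entire curve with relatively compact image.
\end{Thm}

\begin{Lem}\label{liouville}
If $c\colon\C\to D$ is holomorphic with relatively compact image, then $M$ is invariant under translation by each element of $K=c(\C)-c(0)$.
\end{Lem}

\begin{proof}
The set of $x\in D$ with $x+K\Subset D$ is open and non-empty. For such $x$, Liouville's theorem shows that $\dist(\cdot,M)$ is constant on $x+K$. So this set is also closed in $D$, and equals $D$. Letting $x$ tend to $M$ gives $M+a\subset M$ for $a\in K$. Equality follows because $M$ is a compact connected manifold.
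\end{proof}

\subsection{The case of a linear leaf}

\begin{Prop}\label{linear}
If $M$ has a linear leaf, then the conclusion of Main Theorem holds.
\end{Prop}

\begin{proof}
The closure of the leaf is a translate of a real subtorus of real codimension one or two. In the first case it equals $M$, which is of type (1). In the second case the leaf is a fiber of $\pi\colon X\to E=X/T$, where $T$ is a complex subtorus of codimension one. If some fiber of $\pi$ misses $M$, then $M$ is $T$-invariant by Lemma \ref{liouville}, and is of type (2).

So we assume that every fiber meets $M$, and show that $M$ is a scroll. Write $L_a=\pi^{-1}(a)$, and let $A\neq\emptyset$ be the closed set of $a\in E$ with $L_a\subset M$. Take linear coordinates $(z,w)\in\C\times\C^{n-1}$ in which $\pi$ is given by $z$.

\emph{Step 1: the set $A$ is finite.} Let $a\in A$, and translate $z$ so that $a$ corresponds to $z=0$. On $M$ near $L_a$, the function $|z|$ is comparable to the distance from $L_a$. There we have $T^{1,0}M=\ker(dz-g)$, where $g=\sum g_j\,dw_j$ has CR coefficients vanishing on $L_a$. The derivatives $\partial_z^kg_j$ are holomorphic on the compact leaf $L_a$, hence constant. So the Taylor series of $g$ at every point of $L_a$ is
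\begin{equation}\label{formal}
\sum_{k\geq1}z^k\ell_k,
\end{equation}
with constant forms $\ell_k$ in $dw$.

Write the nearby plaques as $z=\phi(w,t)$, with $\phi(w,0)=0$. Differentiating $d_w\phi=g$ at $t=0$ gives $d_w\phi_t=\phi_t\ell_1$. If $\ell_1=0$, the real line $dz(TM)=\R\phi_t$ is a fixed line $\R c$ along $L_a$. Then $\im(z/c)=O(|z|^2)$ on $M$, and the fiber $z=i\varepsilon c$ misses $M$ for small $\varepsilon>0$. Hence $\ell_1\neq0$. It follows that $g\neq0$ for small $z\neq0$, so $a$ is isolated in $A$.

\emph{Step 2: $\partial\gamma/\partial w_j=0$ on $M$,} in the sense of \S\ref{CRmaps}. By \eqref{formal}, the CR function $s=\partial g_i/\partial w_j$ vanishes to infinite order on $L_a$. Fix a small $\varepsilon>0$. For each $k$, the function $s/z^k$ is continuous on $M\cap\{|z|\leq\varepsilon\}$ and zero on $L_a$. If its maximum modulus is positive, choose a maximum point with $|z|$ as large as possible. This point has $|z|=\varepsilon$. Indeed, otherwise $s/z^k$ would be constant on a plaque through it, while $z$ is an open map on that plaque. Thus $|s|\leq(|z|/\varepsilon)^k\sup|s|$ for all $k$, and $s=0$ near $L_a$.

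The closure of every leaf meets $\pi^{-1}(A)$. Indeed, suppose that it misses $L_a$. Pull back a non-constant holomorphic function on $E\setminus\{a\}$, and maximize its modulus on the closure. The leaf through a maximum point is a fiber of $\pi$.

Now $\partial\gamma/\partial w_j$ is a CR section of $\gamma^*T\CP^{n-1}$ that vanishes near $\pi^{-1}(A)$. By the identity theorem it vanishes on every leaf. By \eqref{contact},
\begin{equation}\label{dgamma}
d\gamma=(\partial_z\gamma)\,dz\quad\text{on }TM.
\end{equation}

\emph{Step 3: $\F$ is defined by a closed meromorphic form.} Suppose that a leaf is tangent to a fiber at $p$. Then $g$ is defined near $p$ and $g(p)=0$. Along the leaf, \eqref{dgamma} gives the linear system $dg_j=(\partial_zg_j)\,g$. So $g$ vanishes on the plaque, and the leaf is a fiber.

Therefore the leaves of $M^\circ=M\setminus\pi^{-1}(A)$ are transverse to the fibers, and $\pi\colon M^\circ\to E\setminus A$ is a proper submersion. Paths in $E\setminus A$ can be lifted along leaves, so each leaf of $M^\circ$ maps onto $E\setminus A$.

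The components of the fibers of $\pi|_{M^\circ}$ form a finite unramified covering of $E\setminus A$. By \eqref{dgamma}, $\gamma$ descends to a holomorphic map on this covering. Near $a\in A$, each branch of $g$ is bounded, so it has a convergent Puiseux series, which must equal \eqref{formal}. Thus all branches agree near $a$, and hence everywhere. So $g=g(z)$ has meromorphic coefficients on $E$, and its zero set is $A$.

Fix $a\in A$ and put $\ell=\ell_1$. Differentiating $dz=g$ along the leaves near $L_a$ gives $g(z)\wedge g'(z)=0$. Hence $g=g_0(z)\ell$ for an elliptic function $g_0$, with $g_0=z+O(z^2)$ at $a$. The zeros of $g_0$ are the points of $A$, and they are simple by Step 1. The closed form
\[
\Omega=\ell-\frac{dz}{g_0(z)}
\]
defines $\F$ on $M^\circ$.

\emph{Step 4: $\im\Omega$ vanishes on $TM^\circ$.} The function $\psi=\exp\int dz/g_0$ is a local coordinate of $E$ at $a$. Regarding $\ell$ also as a linear function of $w$, we get the local first integral $\psi(z)e^{-\ell(w)}$ of $\F$.

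A transversal $\{w=w_0\}$ meets $M$ in a smooth curve $\Gamma$ through $\psi=0$. The holonomy of $L_a$ along a period $\lambda$ of $T$ acts on $\Gamma$ by $\psi\mapsto e^{\ell(\lambda)}\psi$. Since $\ell|_T\neq0$, some period has $\re\ell(\lambda)<0$. By Lemma \ref{segment}, $\Gamma$ is a line in the coordinate $\psi$. As $w_0$ is arbitrary, $\im\Omega$ vanishes on $TM^\circ$ near $L_a$.

The restriction of $\im\Omega$ to $M^\circ$ is closed and annihilates $T\F$. So it has the form $b(t)\,dt$ in foliated charts, and its zero set is saturated. Every leaf of $M^\circ$ approaches $L_a$ by Step 3. Hence this restriction is zero, and $M$ is a Levi scroll.
\end{proof}

\section{Bochner--Hartogs type extension theorem for CR maps}

In this section $X$ is any complex manifold. The linear extension theorem of \cite{A} is proved by solving a weighted $\dbar$-equation. For maps we show instead that the formal Taylor series converge. The Schwarz lemma is used as in Andreotti's work on pseudoconcave spaces \cite{An}. The statement is an analogue, for non-compact leaves, of the formal principle for compact submanifolds with positive normal bundle \cite{CG,H81}.

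\begin{Thm}\label{extension}
If $N$ is partially positive, then every $\Cont^\infty$ CR map $\sigma$ from $M$ to a complex manifold $Y$ extends holomorphically to a neighborhood of $M$.
\end{Thm}

\begin{proof}
Fix a metric $h$ on $N$ as in the definition, and hermitian metrics on $X$ and $Y$. Coordinate vectors are measured in the maximum norm. We first choose charts adapted to $h$.

\begin{Lem}\label{charts}
There are constants $0<\delta<\varepsilon<R$ and $0<q<1$, and for each $p\in M$ a holomorphic embedding $\chi_p$ of $\{(z,w)\in\C^{n-1}\times\C:|z|,|w|<R\}$ into $X$, with these properties.
\begin{enumerate}
\item[(a)] $\chi_p(0)=p$, and $\chi_p$ maps $\{w=0\}$ into a leaf. The differentials of $\chi_p$ and $\chi_p^{-1}$ are bounded uniformly in $p$.
\item[(b)] The $h$-norm $\mu_p(z)$ of $d\chi_p(\partial_w)$ at $(z,0)$ satisfies $\mu_p(0)=1$. Moreover $\mu_p(z)\leq q^2$ whenever $|z_1|=\varepsilon$ and $|z_j|\leq\delta$ for all $j\geq2$.
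\end{enumerate}
The radius $R$ can be taken arbitrarily small.
\end{Lem}

\begin{proof}
Near a given point, write the plaques as graphs $w=\phi(z,t)$, with $\Theta_h$ positive in the $z_1$-direction. For $p$ nearby, center $z$ at $p$ and replace $w$ by $w-\phi(z,t(p))$. Then multiply $w$ by the exponential of a quadratic polynomial in $z_1$, depending continuously on $p$, to obtain
\[
\log\mu_p(z_1,0,\dots,0)=-c_p|z_1|^2+O(|z_1|^3),\qquad c_p\geq c>0.
\]
Finitely many such families cover $M$. Choose $R$, $\varepsilon$, $q$ and $\delta$, in this order.
\end{proof}

Next choose charts $\psi_p$ of $Y$ with $\psi_p(\sigma(p))=0$, by translating finitely many fixed charts. We may assume that they are defined and uniformly bi-Lipschitz on the balls of a fixed radius $2b_0$ about the points $\sigma(p)$. Take $R$ so small that $\sigma(\chi_p(z,0))$ stays within $b_0$ of $\sigma(p)$. Let
\[
S_p(z,w)=\sum_{j\geq0}a_{p,j}(z)w^j
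\]
be the formal expansion of $\psi_p\circ\sigma\circ\chi_p$ along $w=0$. Each $a_{p,j}$ is holomorphic. For fixed $j$, it is bounded on $|z|\leq\varepsilon$ uniformly in $p$.

Give $\mathcal A_k=H^\infty(\D)/\zeta^{k+1}H^\infty(\D)$ the quotient norm. The norm of a $k$-jet is thus the least sup norm of a holomorphic function on the unit disc having that jet. This is a Banach algebra, and composition with a holomorphic self-map of $\D$ fixing $0$ does not increase the norm. Working componentwise, put
\[
J_p(z,r)=\sum_{j=1}^ka_{p,j}(z)r^j\zeta^j\in\mathcal A_k^{\dim Y},\qquad
B_k(r)=\sup_{p\in M,\ |z|\leq\delta}\|J_p(z,r)\|.
\]
For fixed $k$, $B_k(r)$ is finite and tends to $0$ as $r\to0$. The next two lemmas compare $B_k(r)$ and $B_k(qr)$ in opposite directions.

\begin{Lem}\label{up}
There are $C_1,r_1,b>0$, independent of $k$, such that
\[
B_k(r)\leq C_1\bigl(r+B_k(qr)\bigr)\quad\text{whenever $r\leq r_1$ and $B_k(qr)\leq b$.}
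\]
\end{Lem}

\begin{proof}
The letter $C$ denotes constants independent of $k$, $p$ and $r$. By the maximum principle in $z_1$, it suffices to estimate $J_p(z^*,r)$ when $|z_1^*|=\varepsilon$ and $|z_j^*|\leq\delta$ for $j\geq2$. Put $p'=\chi_p(z^*,0)$ and write
\[
\chi_{p'}^{-1}\circ\chi_p(z^*,r\zeta)=\bigl(u(\zeta),\,qr\,v(\zeta)\bigr),\qquad\zeta\in\D.
\]
Then $u(0)=0$ and $v(0)=0$. Lemma \ref{charts} and Cauchy's estimates give $|u|\leq Cr$ and $|qr\,v|\leq q^2r+Cr^2$. So $|u|\leq\delta/2$ and $|v|<1$ if $r_1$ is small.

Expand $J_{p'}(z,qr)=\sum_\alpha c_\alpha z^\alpha$. Cauchy's estimates give $\|c_\alpha\|\leq\delta^{-|\alpha|}B_k(qr)$. The $k$-jet of $S_{p'}(u,qr\,v)$ is
\[
a_{p',0}(u)+\sum_\alpha(c_\alpha\circ v)\,u^\alpha.
\]
Since $a_{p',0}(0)=0$, this jet is represented by a holomorphic map $G$ on $\D$ with $G(0)=0$ and $|G|\leq Cr+2^{n-1}B_k(qr)$.

If $r_1$ and $b$ are small, then $\tilde G=\psi_p\circ\psi_{p'}^{-1}\circ G$ is defined on $\D$. By the invariance of Taylor series, $\tilde G-\tilde G(0)$ represents $J_p(z^*,r)$. Its sup norm is at most $C\sup|G|$.
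\end{proof}

\begin{Lem}\label{down}
For each $m$ there is $C'_m$ such that $B_k(qr)\leq q^mB_k(r)+C'_mr$ for all $k\geq m$ and $r\leq1$.
\end{Lem}

\begin{proof}
Let $G$ represent $J_p(z,r)$, and let $P$ be its Taylor polynomial of degree $m-1$. Then $\sup_\D|P|\leq C'_mr/2$, with $C'_m$ independent of $k$, $p$ and $z$. The function $G(q\zeta)$ represents $J_p(z,qr)$. The Schwarz lemma, applied to $G-P$, gives
\[
|G(q\zeta)|\leq q^m\bigl(\sup|G|+\sup|P|\bigr)+\sup|P|.\qedhere
\]
\end{proof}

Fix $m$ with $C_1q^m\leq1/2$. The two lemmas give a constant $C_2$ such that, for all $k\geq m$ and $r\leq\min(r_1,1)$,
\[
B_k(qr)\leq b\quad\Longrightarrow\quad B_k(r)\leq C_2r.
\]
Put $r_0=\min(r_1,1,b/C_2)$. For each $k$ we have $B_k(q^jr_0)\leq b$ when $j$ is large. Descending induction on $j$ gives $B_k(r_0)\leq b$ for every $k\geq m$. Hence
\[
|a_{p,j}(z)|\leq b\,r_0^{-j}\qquad(j\geq1,\ |z|\leq\delta,\ p\in M).
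\]
So the Taylor series of $\sigma$ at $p$ converges on a ball about $p$, with radius and bound independent of $p$.

In fixed local charts, this series is $\sigma_p(x)=\sum_\alpha\partial^\alpha\sigma(p)(x-p)^\alpha/\alpha!$. The uniform bounds allow termwise differentiation in $p\in M$, and the result is zero by \eqref{contact}. Thus $\sigma_p$ is locally independent of $p$. In particular $\sigma_p(p')=\sigma(p')$ for $p'\in M$ near $p$. These local extensions glue, because a real hypersurface is a set of uniqueness.
\end{proof}

\begin{Thm}\label{analytic}
If $N$ is partially positive, then $\F$ extends to a holomorphic foliation near $M$, and $M$ is real analytic.
\end{Thm}

\begin{proof}
Apply Theorem \ref{extension} to $p\mapsto T_p^{1,0}M$, which is a CR section of the bundle of hyperplanes in $T^{1,0}X$. By uniqueness the extension is again a section, so it is a holomorphic hyperplane field near $M$. A local defining form $\omega$ satisfies $\omega\wedge d\omega=0$ at the points of $M$, hence identically. This extends $\F$. In a holomorphic foliated chart, $M$ is the product of a plaque and a smooth curve $\Gamma\subset\C$. Consequently the set $U$ of points near which $M$ is real analytic is open and saturated.

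We now find contracting holonomy in the closure of any leaf, as in \cite{BLM}. On the disc $\chi_p(z_1,0,\dots,0)$ write $\partial_t=e(z_1)\partial_w$ in $N$, where $e$ is holomorphic and has no zeros. At some point $p'$ of the circle $|z_1|=\varepsilon$ we have $|e|\leq|e(0)|$. By Lemma \ref{charts}, the holonomy from $p$ to $p'$ has derivative at most $q^2$ with respect to $h$.

Fix a line field on $M$ transverse to $\F$. Let $I_p$ be its integral segment centered at $p$, of a small fixed $h$-length. The holonomy then maps $I_p$ into $I_{p'}$ with derivative at most $q$. Iterating $p\mapsto p'$ produces a sequence $p_0,p_1,\dots$ in a given leaf. Choose $i<j$ with $j-i$ large and $p_j$ close to $p_i$. The holonomy from $p_i$ to $p_j$, followed by projection along plaques, is a contraction of $I_{p_i}$ into itself. Its fixed point $x$ lies in the closure of the leaf.

The corresponding holonomy germ of the extended foliation at $x$ is holomorphic and contracting, and it preserves $\Gamma$. By Koenigs' theorem it is linear in some holomorphic coordinate. Lemma \ref{segment} gives $x\in U$. As $U$ is open and saturated, it contains the given leaf.
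\end{proof}

\begin{Cor}\label{chaotic}
If $X$ is K\"ahler and $\F$ has no transverse invariant measure, then $M$ is real analytic.
\end{Cor}

\begin{proof}
Deroin and Kleptsyn \cite{DK} proved that, for a smooth codimension one foliation of a compact manifold without transverse invariant measure, every harmonic measure $m$ has negative Lyapunov exponent $\int\Delta_\F\log|\partial_t|_h\,dm$. This integral equals $-\frac12\int\tr\Theta_h\,dm$. Apply Lemma \ref{HB} and Theorem \ref{analytic}.
\end{proof}

Type (2) in Main Theorem shows that the hypothesis on invariant measures cannot be dropped.

\begin{Cor}\label{stein}
If $X$ is compact K\"ahler and $n\geq3$, then $X\setminus M$ is not Stein.
\end{Cor}

\begin{proof}
Suppose that it is Stein, and let $\kappa$ be a K\"ahler form. Since $2n-2>n$, the form $\kappa^{n-1}$ is exact on $X\setminus M$. It is therefore exact on the boundary of a tubular neighborhood of $M$. This boundary is a double covering of $M$, so $\kappa^{n-1}$ is exact on $M$. A transverse invariant measure would define a closed current on $M$ that is positive on $\kappa^{n-1}$, so there is none. By Corollary \ref{chaotic}, $M$ is real analytic. This contradicts Ohsawa's theorem quoted in \S1.
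\end{proof}

\section{A Bogomolov type inequality}

Bogomolov \cite{Bo} showed that a line subsheaf of the cotangent bundle of a projective surface is never big. We adapt the differential geometric approach to such inequalities, due to Hitchin \cite{Hi} and Simpson \cite{S}, to metrics that blow up along $M$ as in the problem of Loewner and Nirenberg \cite{LN}. The result serves here only as a step in the case of two-dimensional tori, but flatness would not shorten its proof.

\begin{Prop}\label{bogomolov}
Let $X$ be a compact connected K\"ahler surface, $\mathcal N$ a holomorphic line bundle, and $\omega\in H^0(X,\Omega_X^1\otimes\mathcal N)$. Suppose that $M$ is real analytic, that $\omega$ has no zeros on $M$, and that $\ker\omega=T^{1,0}M$ along $M$. Then $c_1(\mathcal N)^2\leq0$.
\end{Prop}

\begin{proof}
After passing to a double covering of $X$ if necessary, we have $M=\{\rho=0\}$ for a smooth $\rho\colon X\to\R$ with $d\rho\neq0$ on $M$.

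A metric $h$ on $\mathcal N$ over an open set has a curvature form $\Theta$. It also defines the smooth semipositive form $\eta=\frac i2|e|_h^2\,\omega_e\wedge\overline{\omega_e}$, where $\omega=\omega_e\otimes e$. Away from the zeros of $\omega$ we can choose the holomorphic frame $e$ so that $\omega_e=dt$, with $t=x+iy$ holomorphic. If $|e|_h^2=e^{-\varphi}$, then
\[
\Theta=dd^c\varphi,\qquad\eta=e^{-\varphi}dx\wedge dy,\qquad
dd^c\eta=(d\varphi\wedge d^c\varphi-\Theta)\wedge\eta.
\]
Since $\eta^2=0$, we obtain
\begin{equation}\label{pointwise}
\Theta^2=(\Theta+\eta)^2-2\,\Theta\wedge\eta\leq(\Theta+\eta)^2+2\,dd^c\eta.
\end{equation}
By continuity this also holds at the zeros of $\omega$. We shall make $\Theta+\eta$ primitive on $X\setminus M$ and then integrate.

\emph{Step 1: a model metric.} Since $M$ is real analytic, near each of its points we can choose $t$ so that $M=\{y=0\}$. The transverse Poincar\'e metric $\varphi=\log y^2$ satisfies $\Theta+\eta=0$. Another choice of $t$ has the form $H(t)$, where $H$ is holomorphic and real on $\R$. The ratio of the two metrics is
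\[
\frac{(\im H(t))^2}{y^2|H'(t)|^2}.
\]
It is real analytic, even in $y$, and equal to $1$ for $y=0$. We glue the logarithms of these metrics, and of any metric away from $M$, by a partition of unity. This gives a metric $h_0$ on $\mathcal N|_{X\setminus M}$ whose weight in each chart near $M$ is
\[
\varphi_0=\log y^2+ky^2,\qquad k\text{ smooth across }M.
\]
Let $\Theta_0$ and $\eta_0$ be the associated forms. Then
\[
F_0:=\Theta_0+\eta_0=dd^c(ky^2)+y^{-2}(e^{-ky^2}-1)\,dx\wedge dy
\]
extends smoothly to $X$. Moreover $\Theta_0^2$ is bounded, because
\[
dd^c(ky^2)\wedge dx\wedge dy=y^2\,dd^ck\wedge dx\wedge dy.
\]

\emph{Step 2: the model computes $c_1(\mathcal N)^2$.} Let $\vartheta\colon\R\to[0,1]$ be smooth and even, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Put $\vartheta_\varepsilon=\vartheta(\rho/\varepsilon)$. The metric $\rho^2h_0$ extends to a smooth metric over $X$. Its curvature $\Theta_s$ satisfies $\Theta_0=\Theta_s+dd^c\log\rho^2$. By Stokes' theorem,
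\begin{align*}
\int_X\vartheta_\varepsilon(\Theta_0^2-\Theta_s^2)
&=-4\int_X\frac{\vartheta'(\rho/\varepsilon)}{\varepsilon\rho^2}\,d\rho\wedge d^c\rho\wedge(\rho\,\Theta_s+dd^c\rho)\\
&=\int_\R\frac{\vartheta'(s/\varepsilon)}{\varepsilon s^2}\,G(s)\,ds.
\end{align*}
Here $G$ is obtained by integrating over the levels of $\rho$. It is smooth near $0$ and independent of $\varepsilon$. As $\vartheta'$ is odd, the Taylor terms of $G$ of degrees $0$ and $2$ contribute nothing. So the integral is $c/\varepsilon+O(\varepsilon)$ for a constant $c$. The left side is bounded by Step 1, which forces $c=0$. Hence
\begin{equation}\label{chern}
\lim_{\varepsilon\to0}\int_X\vartheta_\varepsilon\,\Theta_0^2=\int_X\Theta_s^2=4\pi^2c_1(\mathcal N)^2.
\end{equation}

\emph{Step 3: correction of the metric.} Let $\Lambda$ be contraction with the K\"ahler form, and let $\Delta=\Lambda dd^c$. For $h=e^fh_0$ we have $\Theta=\Theta_0-dd^cf$ and $\eta=e^f\eta_0$. So $\Theta+\eta$ is primitive exactly when
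\begin{equation}\label{KW}
\Delta f=V(e^f-1)+Q,\qquad V=\Lambda\eta_0\geq0,\quad Q=\Lambda F_0\in\Cont^\infty(X).
\end{equation}
We claim that \eqref{KW} has a smooth solution on $X\setminus M$ with
\begin{equation}\label{decay}
f=O(|\rho|^{7/4}),\qquad df=O(|\rho|^{3/4}).
\end{equation}

Solve $\Delta\tau=-\sup|Q|$ on each component of $X\setminus M$, with $\tau=0$ on the boundary. Then $0\leq\tau\leq C|\rho|$. The functions $\tau$ and $-\tau$ are a supersolution and a subsolution of \eqref{KW}. The method of sub- and supersolutions gives solutions between them on the sets $\{|\rho|>1/j\}$. By interior elliptic estimates, a subsequence converges to a smooth solution $f$ on $X\setminus M$ with $|f|\leq\tau$.

Rewrite the equation as $(\Delta-\tilde V)f=Q$, where $\tilde V=V(e^f-1)/f\geq0$. Put $\nu=\Lambda(d\rho\wedge d^c\rho)$, which is positive near $M$. As $\rho\to0$,
\[
\tilde V=(2+o(1))\,\nu\rho^{-2},\qquad
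\Delta|\rho|^{7/4}=\bigl(\tfrac{21}{16}+o(1)\bigr)\,\nu|\rho|^{-1/4}.
\]
So $(\Delta-\tilde V)|\rho|^{7/4}\leq-1$ on a collar $0<|\rho|\leq\rho_0$. The maximum principle, applied there to $C|\rho|^{7/4}\pm f$ with $C$ large, gives the first estimate in \eqref{decay}. It follows that $\Delta f=O(|\rho|^{-1/4})$. The interior gradient estimate on balls of radius comparable to $|\rho|$ gives the second.

\emph{Step 4: integration.} A real primitive $(1,1)$-form on a surface has non-positive square. So for $h=e^fh_0$, inequality \eqref{pointwise} gives
\begin{equation}\label{integrated}
\int_X\vartheta_\varepsilon\,\Theta^2\leq2\int_Xdd^c\vartheta_\varepsilon\wedge\eta.
\end{equation}
The form $dd^c\vartheta_\varepsilon$ is $O(\varepsilon^{-2})$. It is supported in the shell $\varepsilon\leq|\rho|\leq2\varepsilon$, which has volume $O(\varepsilon)$. Since $\rho$ is a smooth multiple of $y$, the first and second derivatives of $\vartheta_\varepsilon$ along the curves $t=\text{const}$ are $O(1)$. Only these derivatives occur in $dd^c\vartheta_\varepsilon\wedge\eta_0$. Hence this form is $O(\varepsilon^{-2})$, and so is $dd^c\vartheta_\varepsilon\wedge\Theta_0=dd^c\vartheta_\varepsilon\wedge(F_0-\eta_0)$.

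Using $dd^c(df\wedge d^cf)=-(dd^cf)^2$ and \eqref{decay}, we get
\begin{align*}
\int_X\vartheta_\varepsilon(\Theta^2-\Theta_0^2)
&=-2\int_Xf\,dd^c\vartheta_\varepsilon\wedge\Theta_0-\int_Xdd^c\vartheta_\varepsilon\wedge df\wedge d^cf\\
&=O(\varepsilon^{3/4})+O(\varepsilon^{1/2}).
\end{align*}
By \eqref{chern}, the left side of \eqref{integrated} therefore tends to $4\pi^2c_1(\mathcal N)^2$.

For the right side, write $\eta=F_0-\Theta_0+(e^f-1)\eta_0$. The form $\Theta_0$ is closed on $X\setminus M$, and $F_0$ is smooth on $X$. Thus
\[
\int_Xdd^c\vartheta_\varepsilon\wedge\eta
=\int_X\vartheta_\varepsilon\,dd^cF_0+O(\varepsilon^{3/4})
\longrightarrow\int_Xdd^cF_0=0.\qedhere
\]
\end{proof}

Equality holds for the boundaries of the disc bundles in flat ruled surfaces considered in \cite{A}, and for Levi scrolls in two-dimensional tori.

\section{Proof of Main Theorem}

\begin{proof}[Proof of Main Theorem]
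By Proposition \ref{linear}, it suffices to find a linear leaf. Suppose that there is a pair $(X,M)$ without one, and choose it with $n\geq2$ minimal.

\emph{The hypersurface is real analytic.} The metric on $N$ induced by the flat metric has $\tr\Theta\geq0$, with equality exactly where $d\gamma|_{T\F}=0$. If a harmonic measure had $\int\tr\Theta\,dm=0$, its support would consist of linear leaves. So Lemma \ref{HB} gives a metric $h$ with $\tr\Theta_h>0$. By Theorem \ref{analytic}, $M$ is real analytic and $\gamma$ extends holomorphically near $M$. There is also no compact leaf. On such a leaf $N$ would be flat, and $\tr\Theta_h$ would have integral zero.

\emph{Its complement is Stein.} Let $S$ be the closed group of translations preserving $M$, and let $v$ be in its Lie algebra. The flow of $v$ preserves $\F$. So the class $s$ of $v$ in $TM/T\F$ has the form $a(t)\partial_t$ in real analytic foliated charts, with $a$ real analytic.

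Suppose that $s\not\equiv0$. Its zero set is closed, saturated and transversely discrete. It is thus a union of compact leaves, and so it is empty. At a minimum point of $|s|_h$ we then have $\tr\Theta_h=-\Delta_\F\log|s|_h^2\leq0$, which is impossible.

Hence $v$ is everywhere tangent to the leaves, and so is $iv$. The identity component $S^0$ is therefore a complex subtorus, and $M$ descends to a Levi-flat hypersurface of $X/S^0$. As $M$ has no linear leaf, this quotient has dimension at least two, and the image of $M$ has no linear leaf either. By minimality $S$ is finite. Theorem \ref{hirschowitz} and Lemma \ref{liouville} now show that $X\setminus M$ is Stein. Ohsawa's theorem quoted in \S1 gives $n=2$.

\emph{The two-dimensional case.} By the Hartogs--Levi theorem on Stein surfaces, $\gamma$ extends from a neighborhood of $M$ to a meromorphic map on $X$. Write it as $(a_1:a_2)$, where $a_1$ and $a_2$ are sections of a line bundle $\mathcal N$ with finitely many common zeros. None of these zeros lies on $M$, and their number, counted with multiplicity, is $c_1(\mathcal N)^2$. The form $\omega=a_1\,dz_1+a_2\,dz_2$ satisfies the hypotheses of Proposition \ref{bogomolov}. So there are no common zeros, and $\gamma\colon X\to\CP^1$ is holomorphic. It is non-constant, hence surjective.

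Every curve in a torus is nef, and the fibers of $\gamma$ have self-intersection zero. So any two irreducible components of fibers, equal or not, have intersection number zero. It follows that they are all translates of one elliptic curve $T\subset X$.

Consider the fiber over the point of $\CP^1$ that represents the tangent line of $T$. A component $L$ of this fiber is a leaf of the foliation $\ker\omega$. It meets $M$, because $X\setminus M$ is Stein. Hence $L$ is a leaf of $\F$, and it is linear. This contradiction proves the theorem.
\end{proof}

Two questions are suggested by the proof.

\begin{Que}
Theorem \ref{extension} uses the whole Taylor series. Does Main Theorem remain true for Levi-flat hypersurfaces of class $\Cont^2$?
\end{Que}

\begin{Que}
By Main Theorem, every compact $\Cont^\infty$ Levi-flat hypersurface in a torus carries a transverse invariant measure. Is the same true in every compact K\"ahler manifold with vanishing first Chern class?
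\end{Que}

\end{document}
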